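\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}

\makeatletter
\def\@seccntformat#1{\csname the#1\endcsname.\hspace{2ex}}
\renewcommand{\subsection}{\@startsection{subsection}{2}{\z@}%
 {-3.5ex plus -1ex minus -.2ex}{0ex}{\reset@font\normalsize\bfseries}}
\makeatother
\numberwithin{equation}{subsection}

\newtheoremstyle{thm}{1em}{3pt}{\itshape}{}{\bf}{. ---}{0.5em}{}
\newtheoremstyle{dfn}{1em}{3pt}{}{}{\bf}{. ---}{0.5em}{}
\swapnumbers
\theoremstyle{thm}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{cor}[subsection]{Corollary}
\newtheorem*{thm*}{Theorem}
\newtheorem*{lem*}{Lemma}
\newtheorem*{prop*}{Proposition}
\theoremstyle{dfn}
\newtheorem{rem}[subsection]{Remark}
\newtheorem*{rem*}{Remark}

\newcommand{\E}{\mathcal{E}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\QQ}{\mathcal{Q}}
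\newcommand{\D}{\mathcal{D}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\mr}[1]{\mathrm{#1}}
\newcommand{\Isoc}{\mathrm{Isoc}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\RG}{\mathbb{R}\Gamma}
\newcommand{\Mm}{M^{\mathrm{mod}}}
\DeclareMathOperator{\coker}{coker}

\begin{document}
\title{Beilinson's equivalence for the convergent cohomology of affine varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
 We prove that, on a closed subvariety of a torus in characteristic $p$,
 the convergent cohomology of an $F$-isocrystal vanishes in all degrees
 greater than one once the logarithms of the coordinates are adjoined.
 We deduce Beilinson's equivalence for convergent isocrystals whose
 constituents admit Frobenius structures, on every affine variety, with
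 arbitrary singularities. In other words, affine varieties are crystalline
 $K(\pi,1)$ spaces, although their cohomology is in general infinite
 dimensional.
\end{abstract}

\section*{Introduction}
By a theorem of Beilinson \cite{Be}, the cohomology of a complex variety
with holonomic coefficients can be read off from the abelian category of
coefficients: every cohomology class is a Yoneda extension. Abe and Caro
\cite{AC} proved the $p$-adic counterpart, for overholonomic modules built
out of modules with Frobenius structure. Their modules are overconvergent at
infinity. This is essential to the proof, which fibers the variety in curves
and uses the finiteness of the direct images. Without overconvergence one
obtains convergent cohomology. For a smooth variety this is rational
crystalline cohomology, and it is what arithmetic $\D$-modules compute on a
formal scheme that is not proper. On an affine variety it is in general
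neither finite dimensional nor Hausdorff, and direct images have infinite
rank.

We show that an equivalence holds here too, and that isocrystals suffice for
it. Let $\Isoc_F(X)$ be the thick category of convergent isocrystals generated
by those admitting a Frobenius structure. For {\em every affine variety} $X$,
however singular, we prove (Theorem \ref{main}) that
\begin{equation*}
 D^{\mr{b}}(\Isoc_F(X))\xrightarrow{\sim}D^{\mr{b}}_{\mr{isoc},F}(X).
\end{equation*}
Thus the convergent cohomology of $X$ is the cohomology of its Tannakian
fundamental group. This is a crystalline counterpart of Achinger's theorem
\cite{Ac} that connected affine $\mathbb{F}_p$-schemes are $K(\pi,1)$ for
finite \'etale coefficients. We also show that the Ext groups of convergent
$F$-isocrystals on $X$ are the absolute (syntomic) cohomology groups.

Both results come from a vanishing theorem (Theorem \ref{vanishing}). If $X$
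is closed in a torus with coordinates $t_1,\dots,t_N$, or is affine and
\'etale over it, then
\begin{equation*}
 H^i\bigl(X,\E[\log t_1,\dots,\log t_N]\bigr)=0
 \qquad(i\geq2,\ \E\in\Isoc_F(X)).
\end{equation*}
So the unipotent objects which serve in \cite{Beglue} and \cite{AC} to build
nearby cycles kill all the cohomology of degree at least two, whatever the
dimension of $X$. The same statement is false for rigid cohomology. It fits
with the theorem of Caro and D'Addezio \cite{CD} that, for $X$ smooth and
affine, the map from rigid to convergent $H^i$ kills the slopes smaller than
$i-1$. It also implies that the derived group of the neutral component of the
fundamental group has cohomological dimension at most one (Corollary
\ref{free}). This is a crystalline analogue of Bogomolov's freeness conjecture
for Galois groups (see \cite{Po}).

The groups above are the local cohomology groups of the module of sections of
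$\E$ with respect to the operators $\theta_l=t_l\partial/\partial t_l$.
Frobenius and its left inverse $\psi$ decompose this module along the spheres
of $\Z_p^N$, in the way familiar from $p$-adic distributions. On each sphere a
single anisotropic form in the $\theta_l$ is invertible, and this makes the
local cohomology behave like that of a principal ideal. When $X$ is not
\'etale over the torus, the argument applies only to sections of moderate
growth on the tube. We prove that such sections represent every class, using
alterations and Tsuzuki's descent theorem. A related growth condition on tubes
is studied in \cite{BCV}. We do not treat isocrystals outside $\Isoc_F$, nor
holonomic modules with singularities on non-proper formal schemes.

In the first section we deduce the main results from the vanishing theorem.
That theorem is proved in the second section, up to the existence of moderate
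cocycles, which occupies the third.
\bigskip

Throughout, $R$ is a complete discrete valuation ring with uniformizer $\pi$,
fraction field $K$ of characteristic zero and perfect residue field $k$ of
characteristic $p$. We fix $q=p^s$ and an automorphism $\sigma$ of $R$ inducing
$x\mapsto x^q$ on $k$. The $q$-th power Frobenius is written $F$. A variety is
a reduced separated $k$-scheme of finite type. All isocrystals are convergent.
We refer to \cite{LS} for the basic properties of tubes and isocrystals.

\section{Convergent isocrystals on affine varieties}

\subsection{}\label{recall}
Let $X$ be an affine variety, embedded as a closed subscheme in a smooth affine
formal $R$-scheme $\PP$. The tube $]X[$ is quasi-Stein. An isocrystal $\E$ on
$X$ is a vector bundle on $]X[$ with a convergent integrable connection, and
$H^i(X,\E)$ is the cohomology of $\Gamma(]X[,\E\otimes\Omega^\bullet)$. If $\E$
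is an $F$-isocrystal, a $\sigma$-linear lifting of Frobenius to $\PP$ gives an
endomorphism $F$ of this complex. We denote by $H^i_{\mr{abs}}(X,\E)$ the
cohomology of $\mr{Cone}(1-F)[-1]$. These groups do not depend on the choices,
as one sees by comparing two embeddings with their product.

An extension of convergent connections is convergent (cf.\ \cite[\S1]{CL}).
Hence $H^1(X,\E)$ classifies the extensions of $\O$ by $\E$ as isocrystals.
Likewise $H^1_{\mr{abs}}(X,\E)$ classifies the extensions as $F$-isocrystals:
a pair $(\omega,m)$ with $d\omega=0$ and $dm=(1-F)\omega$ corresponds to
$\E\oplus\O e$, with $\nabla e=\omega$ and Frobenius $e\mapsto e-m$.

For a finite \'etale morphism $g\colon Y\to X$ there is an exact direct image
$g_*$, right adjoint to $g^*$ and commuting with $F^*$ (cf.\ \cite[\S1]{Cr}).
We have $H^i(X,g_*\G)=H^i(Y,\G)$, and similarly for $H^i_{\mr{abs}}$.

\subsection{}
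Following the definition of $\mr{Hol}_F$ in \cite{AC}, let $\Isoc_F(X)$ be the
full subcategory of isocrystals which are successive extensions of objects $\E$
satisfying $F^{r*}\E\cong\E$ for some $r\geq1$. Morphisms need not commute with
Frobenius.

\begin{lem*}
 The category $\Isoc_F(X)$ is a thick abelian subcategory of the category of
 isocrystals. These subcategories are preserved by tensor products, duals,
 inverse images and finite \'etale direct images.
\end{lem*}
\begin{proof}
 Isocrystals have finite length. Suppose that $F^{r*}\E\cong\E$. The exact and
 faithful functor $F^{r*}$ carries a composition series of $\E$ to a filtration
 of the same length with non-zero quotients, hence to a composition series. It
 therefore permutes the isomorphism classes of the constituents, and some power
 of it fixes all of them. This gives the first claim. The functors in the
 second are exact and commute with $F^*$.
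\end{proof}

Let $D^{\mr{b}}_{\mr{isoc},F}(X)$ be the full subcategory of the derived
category of modules on the convergent topos of $X$, with coefficients in $K$,
formed by the bounded complexes with cohomology in $\Isoc_F(X)$. By the
convergent Poincar\'e lemma \cite{Og}, morphisms $\E_1\to\E_2[i]$ in this
category are the elements of $H^i(X,\E_1^\vee\otimes\E_2)$.

\begin{lem}\label{cover}
 Every affine variety $X$ has a finite \'etale surjective cover which is a
 closed subvariety of a torus.
\end{lem}
\begin{proof}
 We use Abhyankar's cover $\Gm\to\mathbb{A}^1$, $x=t^p+t^{-1}$. It is finite
 and surjective because it is defined by $t^{p+1}-xt+1=0$. It is \'etale
 because $dx=-t^{-2}dt$. Embed $X$ in $\mathbb{A}^N$ and pull back
 $\Gm^N\to\mathbb{A}^N$.
\end{proof}

\subsection{}\label{vanishing}
Let $N\geq1$, and let $\PP$ be an affine formal scheme \'etale over the formal
torus $\mr{Spf}\,R\langle t_1^{\pm1},\dots,t_N^{\pm1}\rangle$. Let $X$ be a
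closed subvariety of the special fiber of $\PP$. We denote by $\LL_\nu$ the
$F$-isocrystal on $X$ of polynomials of degree $\leq\nu$ in variables
$z_1,\dots,z_N$, with $\nabla z_l=dt_l/t_l$. Its Frobenius, for the lifting
$t_l\mapsto t_l^q$, is $z_l\mapsto qz_l$. For $N=1$ the underlying isocrystal
is the $\mathcal{I}^{-\nu,1}$ of \cite{AC}. We have
$\O=\LL_0\subset\LL_1\subset\cdots$, and we put
\begin{equation*}
 H^i(X,\E[\log]):=\varinjlim_\nu H^i(X,\E\otimes\LL_\nu),
\end{equation*}
and similarly for $H^i_{\mr{abs}}$. The next two sections prove the following.

\begin{thm*}
 Let $X$ be as above.
 \begin{enumerate}
  \item For $\E\in\Isoc_F(X)$ we have $H^i(X,\E[\log])=0$ for all $i\geq2$.
        Moreover, there is a $\nu$ such that
        $H^i(X,\E)\to H^i(X,\E\otimes\LL_\nu)$ is zero for all $i\geq2$.
  \item For an $F$-isocrystal $\E$ we have $H^i_{\mr{abs}}(X,\E[\log])=0$ for
        all $i\geq2$.
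 \end{enumerate}
\end{thm*}

\begin{thm}\label{main}
 Let $X$ be an arbitrary affine variety.
 \begin{enumerate}
  \item For $\E_1,\E_2\in\Isoc_F(X)$ and every $i$, the canonical map
        \begin{equation*}
         \Ext^i_{\Isoc_F(X)}(\E_1,\E_2)\to H^i(X,\E_1^\vee\otimes\E_2)
        \end{equation*}
        is bijective. The functor
        $D^{\mr{b}}(\Isoc_F(X))\to D^{\mr{b}}_{\mr{isoc},F}(X)$ is an
        equivalence.
  \item For $F$-isocrystals $\E_1,\E_2$ and every $i$, the canonical map
        \begin{equation*}
         \Ext^i_{F\text{-}\Isoc(X)}(\E_1,\E_2)\to
         H^i_{\mr{abs}}(X,\E_1^\vee\otimes\E_2)
        \end{equation*}
        is bijective.
 \end{enumerate}
\end{thm}
\begin{proof}
 In both cases the target is a $\delta$-functor of $\E_2$ which equals
 $\mr{Hom}(\E_1,\E_2)$ in degree zero. By the usual criterion (cf.\
 \cite[3.1.16]{BBD}), it suffices to show that each class $x$ of degree $i>0$
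 is killed by some monomorphism $\E_2\hookrightarrow\E_2'$ of the category in
 question. For $i=1$, the class $x$ is an extension by \ref{recall}, and we take
 its middle term.

 Let $i\geq2$, and take $g\colon Y\to X$ as in Lemma \ref{cover}. By Theorem
 \ref{vanishing} on $Y$, the class $g^*x$ is killed by
 $g^*\E_2\hookrightarrow g^*\E_2\otimes\LL_\nu$ for some $\nu$. By adjunction,
 $x$ is killed by $\E_2\to g_*(g^*\E_2\otimes\LL_\nu)$. This is a monomorphism
 since $g$ is surjective.

 Finally, both triangulated categories in the first statement are generated by
 $\Isoc_F(X)$. The equivalence therefore follows from the comparison of Ext
 groups.
\end{proof}

\begin{rem*}
 (i) Let $\mathcal{X}$ be a smooth affine formal scheme with special fiber $X$.
 The Ext groups of isocrystals over $\D^\dag_{\mathcal{X},\Q}$ are also
 computed by the de Rham complex (cf.\ \cite[\S3]{Ber}). Hence
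 $D^{\mr{b}}(\Isoc_F(X))\to D^{\mr{b}}(\D^\dag_{\mathcal{X},\Q})$ is fully
 faithful.

 (ii) Let $X$ be smooth and affine, $R=W(k)$ and $q=p$. Then
 $H^i_{\mr{abs}}(X,\O(n))$ is the rational logarithmic de Rham--Witt cohomology
 (cf.\ \cite[\S8]{BMS}). We obtain
 $\Ext^i_{F\text{-}\Isoc(X)}(\O,\O(n))\cong
 H^{i-n}(X,W\Omega^n_{\log})\otimes\Q$.

 (iii) Affineness cannot be dropped. On $\mathbb{P}^1$ all isocrystals are
 constant, while $H^2\neq0$.
\end{rem*}

\begin{cor}\label{free}
 Assume that $k$ is algebraically closed. Let $X$ be a connected affine variety,
 and let $\Pi$ be the Tannakian group of $\Isoc_F(X)$ at a closed point. Let $H$
 be the derived group of the neutral component of $\Pi$. Then $H^i(H,V)=0$ for
 every representation $V$ of $H$ and every $i\geq2$. The unipotent radical of
 $H$ is a free pro-unipotent group.
\end{cor}
\begin{proof}
 Let $g\colon Y\to X$ be a connected finite \'etale cover. Then $\Isoc_F(Y)$ is
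 the category of $g_*\O$-modules in $\Isoc_F(X)$, so the group of $Y$ is the
 stabilizer in $\Pi$ of a point of the fiber. This subgroup has the same neutral
 component as $\Pi$. By Lemma \ref{cover} we may thus assume that $X$ is closed
 in $\Gm^N$.

 The object $\LL_1$ defines a homomorphism $\rho\colon\Pi\to\mathbb{G}_a^N$, and
 $\varinjlim\LL_\nu$ corresponds to the algebra $L:=\O(\mathbb{G}_a^N)$. By
 Theorems \ref{vanishing} and \ref{main}, we have $H^i(\Pi,I\otimes L)=0$ for
 $i\geq2$ and $I$ finite dimensional. Passing to the limit, the same holds for
 every representation $I$.

 Let $H'\subset\ker\rho$ be a closed normal subgroup of $\Pi$, let $V$ be a
 representation of $H'$, and put $I:=\mr{Ind}_{H'}^\Pi V$. Since $\Pi/H'$ is
 affine, $H^i(H',V)=H^i(\Pi,I)$. Now $I$ is an equivariant module over
 $\O(\Pi/H')$, hence over $L$. So $I$ is a direct factor of $I\otimes L$, and
 $H^i(H',V)=0$ for $i\geq2$. Apply this to $H$ and to its unipotent radical. A
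 pro-unipotent group in characteristic zero with vanishing $H^2$ is free (cf.\
 \cite{LM}).
\end{proof}

\section{The vanishing theorem}

\subsection{}
Put $S:=K[\theta_1,\dots,\theta_N]$ and $\m:=(\theta_1,\dots,\theta_N)$. For an
$S$-module $Q$, let $C(Q):=Q\otimes\bigwedge^\bullet(\omega_1,\dots,\omega_N)$
be the Koszul complex, with differential $\sum_l\theta_l\,\omega_l\wedge$. A
{\em Frobenius} on $Q$ is a $\sigma$-linear map $\Phi$ such that
$\theta_l\Phi=q\Phi\theta_l$. It induces an endomorphism $F$ of $C(Q)$, equal to
$q^i\Phi$ in degree $i$.

On $Q[z]=Q[z_1,\dots,z_N]$ we let $\theta_l$ act by
$\theta_l+\partial/\partial z_l$, and we put $\Phi(z_l)=qz_l$. As a module over
the abelian Lie algebra spanned by the $\theta_l$, the part of degree $\leq\nu$
is $\mr{Hom}_K(S/\m^{\nu+1},Q)$. Consequently
\begin{equation}\label{loccoh}
 H^i\bigl(C(Q[z])\bigr)=\varinjlim_\nu\Ext^i_S(S/\m^{\nu+1},Q)=H^i_\m(Q),
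\end{equation}
the local cohomology of $Q$ at $\m$. In degree zero this isomorphism is
evaluation at $z=0$, and it carries $F$ to $\Phi$.

\subsection{}\label{tube}
Let $X\subset\PP$ be as in \ref{vanishing}, and let $\E$ be an $F$-isocrystal on
$X$. Put $M:=\Gamma(]X[,\E)$. This is an $S$-module through
$\theta_l=t_l\partial/\partial t_l$, and $C(M)$ is the de Rham complex of $\E$.
Thus $H^i(X,\E[\log])=H^i_\m(M)$.

Choose $f_1,\dots,f_r\in\O(\PP)$ whose reductions have $X$ as their common zero
set. For $n\geq0$ put
\begin{equation*}
 U_n:=\bigl\{|f_1|,\dots,|f_r|\leq|\pi|^{1/q^n}\bigr\}\subset\PP_K,\qquad
 M_n:=\Gamma(U_n,\E).
\end{equation*}
The $M_n$ are Banach spaces, and $M=\varprojlim M_n$ is a Fr\'echet space.

Let $\phi$ be the $\sigma$-linear lifting of Frobenius with $\phi(t_l)=t_l^q$.
It is finite free, with basis $t^a$ for $a\in\{0,\dots,q-1\}^N$. Since
$\phi(f)\equiv f^q\bmod\pi$, we have $\phi^{-1}(U_n)=U_{n+1}$. The Frobenius
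structure therefore gives injections $\Phi\colon M_n\to M_{n+1}$ and topological
decompositions
\begin{equation}\label{decomp}
 M_{n+1}=\bigoplus_a t^a\Phi(M_n),\qquad
 \theta_l\bigl(t^a\Phi(m)\bigr)=t^a\Phi\bigl((a_l+q\theta_l)m\bigr).
\end{equation}
Define $\psi\colon M_{n+1}\to M_n$ by $\psi(\sum t^a\Phi(m_a)):=m_0$. The maps
$\Phi$ and $\psi$ commute with restriction, so they act continuously on $M$.
They satisfy
\begin{equation*}
 \psi\Phi=1,\qquad\theta_l\Phi=q\Phi\theta_l,\qquad\psi\theta_l=q\theta_l\psi.
\end{equation*}

Fix a Banach norm $\|\cdot\|_0$ on $M_0$, and define Banach norms inductively by
$\|\sum t^a\Phi(m_a)\|_{n+1}:=\max_a\|m_a\|_n$. We also regard them as seminorms
on $M$ and, coefficientwise, on $C(M)$. There is a constant $c_0\geq1$ such
that, for all $n$,
\begin{equation}\label{norms}
 \|\Phi m\|_{n+1}=\|m\|_n,\qquad\|\psi m\|_n\leq\|m\|_{n+1},\qquad
 \|m\|_n\leq c_0\|m\|_{n+1}.
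\end{equation}
Indeed, the last inequality holds for $n=0$ by continuity, and it passes from
$n$ to $n+1$ by (\ref{decomp}).

We call a sequence $(m_j)_{j\geq0}$ in $M$ {\em moderate} if
$\|m_j\|_1\leq c^{j+1}$ for some real number $c$. We put
\begin{equation*}
 \Mm:=\{m\in M\ ;\ (\psi^jm)_{j\geq0}\text{ is moderate}\}.
\end{equation*}
This is an $S$-submodule of $M$, stable under $\Phi$.

\subsection{}\label{elliptic}
By (\ref{decomp}), the operator norms satisfy
$\|\theta_l\|_{n+1}\leq\max(1,|q|\,\|\theta_l\|_n)$. They are thus at most $1$
for $n\geq n_0$, with $n_0$ large. Raising $f_1,\dots,f_r$ to the power
$q^{n_0}$ shifts the numbering by $n_0$. So in the rest of this section we may
and do assume that
\begin{equation}\label{theta}
 \|\theta_l\|_n\leq1\qquad\text{for all }l\text{ and }n.
\end{equation}
Choose a homogeneous polynomial $\Delta\in\Z[\theta_1,\dots,\theta_N]$ of degree
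$N$ whose reduction modulo $p$ is the norm form of
$\mathbb{F}_{p^N}/\mathbb{F}_p$. Then $\Delta(b)$ is prime to $p$ for every
$b\in\Z^N\setminus p\Z^N$.

\begin{lem*}
 The operator $\Delta$ is bijective on $M^{\psi=0}$, and
 $\|\Delta^{-1}m\|_1\leq|q|^{-N}\|m\|_1$ for $m\in M^{\psi=0}$.
\end{lem*}
\begin{proof}
 The kernel of $\psi$ on $M_{n+1}$ is the sum of the $t^a\Phi(M_n)$ with
 $a\neq0$. Write $a=p^vb$ with $b\notin p\Z^N$, so that $v<s$. By
 (\ref{decomp}), the action of $\Delta$ on this summand corresponds to the
 operator
 \begin{equation*}
  \Delta(a+q\theta)=p^{vN}\Delta(b+p^{s-v}\theta)
  =p^{vN}\bigl(\Delta(b)+pT\bigr)
 \end{equation*}
 on $M_n$, where $T\in\Z[\theta]$. By (\ref{theta}) we have $\|T\|_n\leq1$. So
 the operator is invertible, with inverse of norm at most $|q|^{-N}$. Now pass
 to the limit over $n$.
\end{proof}

\subsection{}\label{key}
Let $\Sigma$ be the group of moderate sequences in $M^{\psi=0}$. We make it an
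$S$-module with Frobenius by putting, for $\lambda\in K$,
\begin{equation*}
 \lambda\cdot(m_j):=(\sigma^{-j}(\lambda)m_j),\qquad
 \theta_l\cdot(m_j):=(q^j\theta_lm_j),\qquad
 \Phi(m_0,m_1,\dots):=(0,m_0,m_1,\dots).
\end{equation*}
Then the map
\begin{equation*}
 \epsilon\colon\Mm\to\Sigma,\qquad
 m\mapsto\bigl((1-\Phi\psi)\psi^jm\bigr)_{j\geq0},
\end{equation*}
is $S$-linear and commutes with $\Phi$. The second part of the following lemma
is a variant of Grothendieck's argument for the nilpotence of monodromy.

\begin{lem*}
 \begin{enumerate}
  \item The operators $\Delta$ and $1-\Phi$ are bijective on $\Sigma$.
  \item Each element of $\ker\epsilon$ or of $\coker\epsilon$ is killed by a
        power of $\m$.
  \item We have $H^i_\m(\Mm)=0$ for $i\geq2$, and $1-F$ is surjective on
        $H^1_\m(\Mm)$.
 \end{enumerate}
\end{lem*}
\begin{proof}
 {\bf 1)} The inverse of $\Delta$ is $(m_j)\mapsto(q^{-Nj}\Delta^{-1}m_j)$. It
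 preserves moderate sequences by Lemma \ref{elliptic}. The inverse of $1-\Phi$
 is $(m_j)\mapsto(m_0+\dots+m_j)$.
 \medskip

 \noindent{\bf 2)} Let $(m_j)$ be any sequence in $M$ with
 $\|m_j\|_1\leq c^{j+1}$. Choose $e$ with $|q|^ec_0c<1$, and let $P$ be a
 monomial of degree $e$ in the $\theta_l$. By (\ref{norms}) and (\ref{theta}),
 for $j+1\geq n$ we have
 \begin{equation*}
  \|q^{ej}\Phi^jPm_j\|_n\leq|q|^{ej}c_0^{j+1}\|\Phi^jPm_j\|_{j+1}
  \leq|q|^{ej}(c_0c)^{j+1}.
 \end{equation*}
 Hence $q^{ej}\Phi^jPm_j$ tends to $0$ in $M$.

 Let $m\in\ker\epsilon$, and take $m_j:=\psi^jm$. Then $m=\Phi^jm_j$ for all
 $j$. So $Pm=q^{ej}\Phi^jPm_j$ for all $j$, and $Pm=0$.

 Now let $(m_j)\in\Sigma$. The series $m:=\sum_jq^{ej}\Phi^jPm_j$ converges in
 $M$. Since $\psi Pm_j=0$, we have
 \begin{equation*}
  \psi^um=\sum_{j\geq u}q^{ej}\Phi^{j-u}Pm_j\qquad(u\geq0).
 \end{equation*}
 By (\ref{norms}), $\Phi$ has norm at most $c_0$ for $\|\cdot\|_1$. Thus
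 $\|\psi^um\|_1\leq c$ for all $u$, and $m\in\Mm$. The same formula gives
 $\epsilon(m)=(q^{ej}Pm_j)=P\cdot(m_j)$.
 \medskip

 \noindent{\bf 3)} The element $\Delta\in\m$ is bijective on $\Sigma$, so
 $H^i_\m(\Sigma)=0$ for all $i$. The modules $\ker\epsilon$ and
 $\coker\epsilon$ have no higher local cohomology, by 2). Therefore
 \begin{equation*}
  H^i_\m(\Mm)\cong H^i_\m(\mr{im}\,\epsilon)\cong H^{i-1}_\m(\coker\epsilon)
  \qquad(i\geq1),
 \end{equation*}
 compatibly with $F$. This group is zero for $i\geq2$. For $i=1$ it is
 $\coker\epsilon$, on which $1-\Phi$ is surjective by 1).
\end{proof}

\subsection{}\label{moderate}
To pass from $\Mm$ to $M$ we need the following statement, which is proved in
\ref{endproof}. It holds for any choice of $f_1,\dots,f_r$, without the
normalization (\ref{theta}).

\begin{prop*}
 The map $H^i(C(\Mm))\to H^i(C(M))$ is surjective for every $i$.
\end{prop*}

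\begin{proof}[Proof of Theorem \ref{vanishing}]
 First let $\E$ be an $F$-isocrystal. The module attached to
 $\E\otimes\LL_\nu$ is the part of degree $\leq\nu$ of $M[z]$, and
 $\psi(mz^b)=q^{-|b|}\psi(m)z^b$. So its moderate part consists of the
 polynomials with coefficients in $\Mm$. Apply the proposition to
 $\E\otimes\LL_\nu$ and let $\nu$ grow. By (\ref{loccoh}), we obtain surjections
 \begin{equation*}
  H^i_\m(\Mm)\to H^i_\m(M)=H^i(X,\E[\log])
 \end{equation*}
 commuting with $F$. By Lemma \ref{key}, the target is zero for $i\geq2$, and
 $1-F$ is surjective on it for $i=1$. The long exact sequence of
 $\mr{Cone}(1-F)$ then gives the second part of the theorem.

 Replacing $\sigma$ by its powers and taking extensions, we get
 $H^i(X,\E[\log])=0$ for $i\geq2$ and all $\E\in\Isoc_F(X)$. It remains to find
 a uniform $\nu$. Fix $i$ with $2\leq i\leq N$, and let $Z$ be the Fr\'echet
 space of closed $i$-forms with values in $\E$. Let $Z_\nu$ be the Fr\'echet
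 space of pairs $(a,h)$, where $a\in Z$ and $h$ is a form with values in
 $\E\otimes\LL_\nu$ such that $dh=a$. The images of the $Z_\nu$ cover $Z$. By
 Baire's theorem one of them is not meager, and by the open mapping theorem it
 equals $Z$.
\end{proof}

\begin{rem}
 (i) Suppose that $X$ is the whole special fiber of $\PP$. Then $M$ is a Banach
 space and $\Mm=M$, so the next section is not needed. Moreover, by Lemma
 \ref{key}, $C(M[z])$ is quasi-isomorphic to $[M\to\Sigma]$ compatibly with
 Frobenius, and $1-\Phi$ is bijective on $\Sigma$. Hence
 $H^*_{\mr{abs}}(X,\E[\log])$ is the cohomology of $1-\Phi\colon M\to M$, a
 complex in which the connection no longer appears.

 (ii) Lemma \ref{key} reflects the fact that $x^2y^2$ lies in the ideal
 $(x^3,y^3)$ of the ring of continuous functions on $\Z_p^2$, although this
 fails for polynomials. Over $\mathbb{C}$, this phenomenon was studied by
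 Brenner \cite{Br}.

 (iii) Theorem \ref{vanishing} fails for rigid cohomology. For suitable $K$, let
 $\E$ be the overconvergent Dwork isocrystal of $t_1+t_2$ on $\Gm^2$. Its rigid
 cohomology is one dimensional and lies in degree two. Since $\LL_\nu/\O$ is
 unipotent, $H^2_{\mr{rig}}(\E)\to H^2_{\mr{rig}}(\E\otimes\LL_\nu)$ is
 injective for all $\nu$.
\end{rem}

\section{Cocycles of moderate growth}

\subsection{}\label{banach}
Let $D^{\mr{b}}(\mr{Fr})$ be the homotopy category of bounded complexes of
Fr\'echet $K$-spaces, localized at the continuous quasi-isomorphisms. By the
open mapping theorem, it is the bounded derived category of the exact category
of Fr\'echet spaces.

As $K$ is discretely valued, closed subspaces of Banach spaces are complemented
\cite[\S10]{Sc}. A continuous map to a Banach space is bounded by a single
seminorm, so Banach spaces are injective among Fr\'echet spaces. Hence
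morphisms in $D^{\mr{b}}(\mr{Fr})$ to a bounded complex of Banach spaces are
homotopy classes of continuous chain maps. In particular such complexes form a
full triangulated subcategory. We say that a complex is {\em of Banach type} if
it is a direct factor of one of them in $D^{\mr{b}}(\mr{Fr})$. This property is
stable under shifts, cones and direct factors.

\begin{lem*}
 Let $A$ be a complex of Banach type, and let $|\cdot|$ be a continuous seminorm
 on $A$. There is a continuous seminorm $|\cdot|'$ with the following property.
 For every continuous seminorm $|\cdot|''$ there is a constant $c$ such that
 each cocycle $a$ with $|a|'\leq1$ can be written
 \begin{equation*}
  a=a'+dh,\qquad|a'|''\leq c,\quad|h|\leq c.
 \end{equation*}
\end{lem*}
\begin{proof}
 The identity of $A$ factors in $D^{\mr{b}}(\mr{Fr})$ through a complex $B$ of
 Banach spaces. So there are continuous chain maps $u\colon A\to B$ and
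 $v\colon B\to A'$, a continuous quasi-isomorphism $w\colon A\to A'$, and a
 continuous homotopy $\kappa$ with $w-vu=d\kappa+\kappa d$. Put
 $Q^i:=A^i\oplus A'^{\,i-1}$ and $d(x,y):=(dx,wx-dy)$. This complex is exact. By
 the open mapping theorem, to each continuous seminorm $\eta$ on $Q$ we can
 attach another one, $\eta^+$, such that any $\eta^+$-bounded set of cocycles
 has an $\eta$-bounded set of primitives.

 Take $\eta(x,y):=|x|$. Choose $|\cdot|'$ so that $|a|'\leq1$ implies
 $\|ua\|\leq1$ and $\eta^+(a,\kappa a)\leq1$. Let $a$ run through the cocycles
 with $|a|'\leq1$. The cocycles $d(a,\kappa a)=(0,vua)$ come from the unit ball
 of $B$, so they are bounded for every continuous seminorm. They thus have
 primitives $(a',y)$ for which both $|a'|''$ and $\eta^+(a',y)$ are bounded.
 The differences $(a,\kappa a)-(a',y)$ are $\eta^+$-bounded cocycles, so they
 have primitives $(h,y')$ with $|h|$ bounded. The first component gives
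 $a-a'=dh$.
\end{proof}

\subsection{}\label{descent}
A {\em chart} of a $k$-scheme $X$ consists of a closed immersion into a smooth,
separated, quasi-compact formal $R$-scheme $\PP$, together with a finite affine
open cover of $\PP$. A morphism of charts includes a compatible map of the index
sets. Quasi-projective schemes have charts.

For an isocrystal $\E$, let $\RG(X,\E)$ be the total complex of alternating
\v{C}ech cochains with values in the de Rham complex of $\E$ on $]X[$. This is a
bounded complex of Fr\'echet spaces computing $H^*(X,\E)$, and morphisms of
charts induce continuous maps. Two charts of $X$ are dominated by their product.
So the isomorphism class of $\RG(X,\E)$ in $D^{\mr{b}}(\mr{Fr})$ depends only on
$X_{\mr{red}}$ and $\E$. We drop $\E$ and its inverse images from the notation.
For $Z\subset X$ closed we put
$\RG(X,Z):=\mr{Cone}(\RG(X)\to\RG(Z))[-1]$, using the same $\PP$ for both.

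We use three known results.
\begin{enumerate}
 \item[(a)] If $X=X_1\cup X_2$ is a union of closed subschemes, then $]X_1[$ and
  $]X_2[$ form an admissible cover of $]X[$ (\cite[\S2.2]{LS}). Hence
  $\RG(X,X_1)\to\RG(X_2,X_1\cap X_2)$ is a quasi-isomorphism.
 \item[(b)] Let $Y\to X$ be proper and surjective, and let it be extended to a
  morphism of charts with $\QQ\to\PP$ proper and smooth. Let
  $Y_\bullet\subset\QQ_\bullet$ be the \v{C}ech nerve. Then
  $\RG(X)\to\mr{Tot}\,\RG(Y_\bullet)$ is a quasi-isomorphism. This is Tsuzuki's
  descent theorem \cite[\S2.1]{Ts}, for triples of the form $(X,X,\PP)$.
 \item[(c)] Let $X$ be an integral variety over an algebraically closed field.
  There are an alteration $Y\to X$, with $Y$ smooth and quasi-projective, and a
  finite group $G$ of $X$-automorphisms of $Y$, such that the function field of
  $Y/G$ is purely inseparable over that of $X$ (\cite[7.3]{dJ}).
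\end{enumerate}

\begin{prop*}
 For a quasi-projective variety $X$ and any isocrystal $\E$ on it, the complex
 $\RG(X,\E)$ is of Banach type.
\end{prop*}
\begin{proof}
 {\bf 1)} Suppose that $X$ is smooth. If it is affine, a smooth formal lifting
 is a chart whose complex consists of Banach spaces. The general smooth case
 follows by filtering by the \v{C}ech degree.
 \medskip

 \noindent{\bf 2)} In general we use induction on $\dim X$. For a finite
 extension $k'$ of $k$, the complex of the $k$-variety $X\otimes k'$ is a finite
 direct sum of copies of $\RG(X)$. So we may replace $X$ by $X\otimes k'$. By
 (a) and the induction hypothesis, we may then pass to irreducible components.
 Thus we may assume that $X$ is integral and has an alteration $Y\to X$ with a
 group $G$ as in (c).

 Choose a nowhere dense closed subset $Z\subset X$ such that $G$ acts simply
 transitively on the points of each geometric fiber over $X\setminus Z$. Let
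 $Z'$ be its inverse image in $Y$. By 1) and the induction hypothesis,
 $\RG(Z)$ and $\RG(Y,Z')$ are of Banach type. It is therefore enough to show
 that $\RG(X,Z)$ is a direct factor of $\RG(Y,Z')$ in $D^{\mr{b}}(\mr{Fr})$.
 \medskip

 \noindent{\bf 3)} Fix a chart $\PP$ of $X$ and an immersion
 $Y\hookrightarrow\mathbb{P}^n$. Its translates under $G$ give an equivariant
 closed immersion of $Y$ in $\QQ:=\PP\times(\widehat{\mathbb{P}}^n)^G$, where
 $G$ permutes the factors. With the product cover, this is a chart on which $G$
 acts over $\PP$. We get a continuous map
 \begin{equation}\label{invariants}
  \RG(X,Z)\to\RG(Y,Z')^G.
 \end{equation}
 Its target is a topological direct factor of $\RG(Y,Z')$. So it remains to
 check that it is a quasi-isomorphism, which is a purely algebraic question.

 Let $Z'_b$ be the inverse image of $Z$ in $Y_b$. By (b), applied to $X$ and to
 $Z$, the complex $\RG(X,Z)$ is quasi-isomorphic to
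 $\mr{Tot}\,\RG(Y_\bullet,Z'_\bullet)$. The maps
 \begin{equation*}
  G^b\times Y\to Y_b,\qquad(g_1,\dots,g_b,y)\mapsto(y,g_1y,\dots,g_by),
 \end{equation*}
 extend to a simplicial morphism of charts. As a set, $Y_b$ is the union of
 $Z'_b$ and of these $|G|^b$ closed copies of $Y$, and two copies meet only
 inside $Z'_b$. By (a), the map $\RG(Y_b,Z'_b)\to\prod_{G^b}\RG(Y,Z')$ is a
 quasi-isomorphism. The targets form the standard complex computing the
 cohomology of $G$ with values in $\RG(Y,Z')$. Since $K$ has characteristic
 zero, (\ref{invariants}) is a quasi-isomorphism.
\end{proof}

\begin{lem}\label{difference}
 In the situation of \ref{tube}, let $(h_j)$ be a moderate sequence in $M$.
 There is a moderate sequence $(g_j)$ in $M$ such that $g_{j+1}-\psi g_j=h_j$
 for all $j\geq0$.
\end{lem}
\begin{proof}
 {\bf 1)} Put $\alpha:=|\pi|^{-(q-1)/q}$ and $\beta:=|\pi|^{q-1}$, so that
 $\alpha\beta<1$. We first construct, for each $e\geq1$, a continuous linear map
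 $\tau_e\colon M_1\to M$ with
 \begin{equation}\label{trunc}
  \|\tau_em\|_2\leq c_1\alpha^e\|m\|_1,\qquad
  \|m-\tau_em\|_0\leq c_1\beta^e\|m\|_1,
 \end{equation}
 where $c_1$ does not depend on $e$.

 Put $y_l:=f_l^q/\pi$ for $1\leq l\leq r$. Then $\O(U_1)$ is a quotient of
 $\O(\PP_K)\langle y_1,\dots,y_r\rangle$. We have $|y_l|\leq\alpha$ on $U_2$ and
 $|y_l|\leq\beta$ on $U_0$. Since $]X[$ is quasi-Stein, finitely many elements
 of $M$ generate $M_1$ over $\O(U_1)$. They give a surjection onto $M_1$ from a
 finite free module over $\O(\PP_K)\langle y\rangle$. Fix a continuous
 $K$-linear section of it. To define $\tau_em$, expand $m$ by means of this
 section and keep the terms of degree $<e$ in $y$. The affinoids $U_0$ and $U_2$
 are reduced, so their spectral norms define their topologies. This gives
 (\ref{trunc}).
 \medskip

 \noindent{\bf 2)} Put $c:=(\alpha/\beta)^{e/2}$ and $\tau:=\tau_e$. We take $e$
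 so large that $c_1(\alpha\beta)^{e/2}<1$ and that $c^{-j}\|h_j\|_1$ is bounded.
 Let $V$ be the Banach space of sequences $(x_j)_{j\geq0}$ in $M_1$ with finite
 norm $\sup_jc^{-j}\|x_j\|_1$. With the convention $x_{-1}=0$, define an additive
 operator $\Theta$ on $V$ by
 \begin{equation*}
  (\Theta x)_j:=\bigl(\psi\tau x_{j-1}+\Phi(x_{j+1}-\tau x_{j+1})\bigr)|_{U_1}.
 \end{equation*}
 By (\ref{norms}) and (\ref{trunc}), its norm is at most
 \begin{equation*}
  c_1\max(\alpha^ec^{-1},\beta^ec)=c_1(\alpha\beta)^{e/2}<1.
 \end{equation*}
 Hence there is an $x\in V$ with $x=h+\Theta x$. In other words,
 \begin{equation*}
  x_j=(w_j+\Phi x_{j+1})|_{U_1},\qquad\text{where }
  w_j:=h_j+\psi\tau x_{j-1}-\Phi\tau x_{j+1}\in M.
 \end{equation*}

 \noindent{\bf 3)} This equation extends the $x_j$ to the whole tube. Indeed,
 put $x_j^{(1)}:=x_j$ and $x_j^{(n+1)}:=w_j+\Phi x_{j+1}^{(n)}\in M_{n+1}$. By
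 induction on $n$, the section $x_j^{(n+1)}$ restricts to $x_j^{(n)}$. We obtain
 $\widetilde{x}_j\in M$ extending $x_j$ and satisfying
 $\widetilde{x}_j=w_j+\Phi\widetilde{x}_{j+1}$. Put
 \begin{equation*}
  g_j:=\tau x_{j-1}-\Phi(\widetilde{x}_j-\tau x_j).
 \end{equation*}
 This sequence is moderate by (\ref{norms}) and (\ref{trunc}). Since
 $\psi\Phi=1$, we have
 \begin{equation*}
  g_{j+1}-\psi g_j
  =\widetilde{x}_j-\Phi\widetilde{x}_{j+1}+\Phi\tau x_{j+1}-\psi\tau x_{j-1}
  =h_j.\qedhere
 \end{equation*}
\end{proof}

\subsection{}\label{endproof}
We can now prove Proposition \ref{moderate}. The complex $C(M)$ is $\RG(X,\E)$
for the chart $\PP$ with the trivial cover. It is of Banach type by Proposition
\ref{descent}. Apply Lemma \ref{banach} with $|\cdot|=\|\cdot\|_1$. The
resulting seminorm $|\cdot|'$ is bounded by a multiple of some $\|\cdot\|_\mu$,
and we take $|\cdot|''=\|\cdot\|_{\mu+1}$. We find a constant $c$ such that
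every cocycle $a$ with $\|a\|_\mu\leq1$ can be written
\begin{equation}\label{improve}
 a=a'+dh,\qquad\|a'\|_{\mu+1}\leq c,\quad\|h\|_1\leq c.
\end{equation}

Let $\Psi$ be the map on $C(M)$ equal to $q^{-i}\psi$ in degree $i$. It commutes
with $d$, and $\|\Psi a\|_\mu\leq|q|^{-N}\|a\|_{\mu+1}$. Choose $\lambda\in K$
with $|\lambda|\geq\max(1,c|q|^{-N})$.

Let $a_0$ be a cocycle of degree $i$. After scaling, we may assume that
$\|a_0\|_{\mu+1}\leq1$. Suppose that a cocycle $a_j$ with
$\|a_j\|_{\mu+1}\leq|\lambda|^j$ has been constructed. Applying (\ref{improve})
to $q^N\lambda^{-j}\Psi a_j$, we get
\begin{equation*}
 \Psi a_j=a_{j+1}+dh_j,\qquad\|a_{j+1}\|_{\mu+1}\leq|\lambda|^{j+1},\quad
 \|h_j\|_1\leq|\lambda|^{j+1}.
\end{equation*}
The sequences $(a_j)$ and $(h_j)$ so obtained have moderate coefficients.

There is a sequence $(g_j)$ of forms of degree $i-1$, with moderate
coefficients, such that $g_{j+1}-\Psi g_j=h_j$. Indeed, after the substitution
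$g_j=q^{-(i-1)j}g_j'$, this is Lemma \ref{difference} applied to each
coefficient. Put $b_j:=a_j+dg_j$. Then $(b_j)$ has moderate coefficients, and
\begin{equation*}
 \Psi b_j=a_{j+1}+dh_j+d\Psi g_j=b_{j+1}.
\end{equation*}
Thus $\psi^jb_0=q^{ij}b_j$, and $b_0$ is a cocycle of $C(\Mm)$ cohomologous to
$a_0$. This proves Proposition \ref{moderate}, and completes the proofs of
Theorems \ref{vanishing} and \ref{main}.\qed

\end{document}
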